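\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\def\bP{{\mathbb P}} \def\bE{{\mathbb E}} \def\bZ{{\mathbb Z}}
\def\PP{{\mathbf P}} \def\EE{{\mathbf E}}
\def\sA{{\cal A}} \def\sQ{{\cal Q}}
\def\al{\alpha} \def\lam{\lambda} \def\eps{\varepsilon}
\def\half{{\tfrac12}}
\def\qed{\hfill$\square$\par\medskip}
\def\proof{\smallskip\noindent{\it Proof. }}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\rad}{rad}

\title{Growth exponents for diffusion limited aggregation
with long range jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the growth exponent of diffusion limited aggregation on $\bZ^d$
driven by a symmetric random walk with jump probabilities comparable to
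$|x|^{-d-\al}$, for all $d\ge1$ and $0<\al<d$. When $d=1$ the aggregate of
$n$ particles has diameter $n^{\max(2,1/\al)+o(1)}$. This closes the gap in
the bounds of Amir, Angel, Benjamini and Kozma.
\end{abstract}

\section{Introduction}

The subject of this paper is the rate of growth of diffusion limited
aggregation (DLA) on $\bZ^d$ when the particles make long range jumps. The
aggregate starts as a single site. Particles come in from infinity one at a
time, and each is frozen at the site from which it first tries to jump onto
the aggregate. We ask how the diameter of the aggregate depends on the number
of particles.

Two bodies of earlier work lie behind our results. The first concerns DLA
itself, which goes back to Witten and Sander \cite{WS}. For nearest neighbor
walks Kesten \cite{K1,K2} proved upper bounds on the diameter (see also
\cite{BY}); these are not expected to be sharp. Amir, Angel, Benjamini and
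Kozma introduced the long range model on $\bZ$, and showed that in several
regimes its exponent can be computed. Their results include the following; see
\cite{AABK,AAK}, and \cite{Am} for the infinite aggregate.

\begin{theo}\label{ThmA}
Let $d=1$, let the walk be symmetric, and let the probability of a jump by $x$
be asymptotic to $c|x|^{-1-\al}$. Write $D_n$ for the diameter of the
aggregate of $n$ particles. Almost surely:

\noindent (a) $D_n=n^{2/(\al-1)+o(1)}$ if $2<\al<3$, $D_n=n^{2+o(1)}$ if
$1<\al<2$, and $D_n=n^{1/\al+o(1)}$ if $0<\al<1/3$;

\noindent (b) if $1/3<\al<1$ then
$n^{\max(2,1/\al)+o(1)}\le D_n\le n^{2/(\al(2-\al))+o(1)}$.
\end{theo}

These papers left the exponent open for $1/3<\al<1$. We do not know of a later
improvement of (b), or of any determination of the exponent for the long range
model in dimension $d\ge2$.

The second body of work is the potential theory of walks with long range
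jumps; see for example \cite{BL,BBK,CKW}. The result closest to our purpose is
due to Barlow, Bass and Kumagai \cite[Theorem 1.6]{BBK}, where the precise
definitions can be found.

\begin{theo}\label{ThmB}
For a symmetric walk on $\bZ^d$ and $0<\al<2$, the parabolic Harnack
inequality PHI$(\al)$ is equivalent to the conjunction of a Poincar\'e
inequality, the upper bound $c|x-y|^{-d-\al}$ on the jump kernel, and the
condition UJS that the jump kernel is dominated by its averages over balls.
\end{theo}

We apply estimates resembling some of those behind Theorem \ref{ThmB} to the problem left by Theorem
\ref{ThmA}. In \cite[Proposition 3.3]{BBK} a balayage formula pairs a killed
heat kernel with a source term built from the jump kernel. A near diagonal
heat kernel bound estimates the pairing from below, and UJS stops the source
from concentrating on a small set. The growth of DLA is governed by a source
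term of the same kind, built from the probability of escaping the aggregate.
That function vanishes on the aggregate and so satisfies no Harnack
inequality. Nevertheless similar ingredients give estimates for it which do
not depend on the shape of the aggregate, and these can be iterated from one
scale to the next.

\medskip
Write $|x|=\max_i|x_i|$, $B(x,r)=\{y\in\bZ^d:|y-x|\le r\}$, and $|A|$ for the
cardinality of $A$. Let $J$ be a probability on $\bZ^d$ with $J(0)=0$ and
$J(x)=J(-x)$, and set $J(x,A)=\sum_{y\in A}J(y-x)$. Let $(X_t,\bP^x)$ be the
continuous time walk which jumps from $x$ to $y$ at rate $J(y-x)$. Put
$T_A=\inf\{t\ge0:X_t\in A\}$ and $\tau_B=T_{B^c}$. The transition
probabilities of $X$ are denoted by $p_t(x,y)$, and those of $X$ killed at
$\tau_B$ by $p^B_t(x,y)$.

We always take $0<\al<d$, and we set
$$ \beta=\al\wedge2,\qquad \theta=\half(\al+\beta-d). $$
Thus $\beta<d$ and $\theta<1$. For $r\ge1$ let $\phi(r)=r^\beta$ if $\al\ne2$,
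and $\phi(r)=r^2/\log(er)$ if $\al=2$. Define
\begin{equation}\label{scales}
\kappa(r)=\frac{r^d}{\phi(r)},\qquad N(r)=\big(r^\al\kappa(r)\big)^{1/2},
\qquad \psi(r)=\frac{N(r)}{\kappa(r)}=\frac{r^\al}{N(r)}.
\end{equation}
If $\al\ne2$ these are $r^{d-\beta}$, $r^{(d+\al-\beta)/2}$ and $r^\theta$.
If $\al=2$ then $\psi(r)=r^\theta(\log(er))^{-1/2}$.

Next we list the conditions and the objects that we use.

\smallskip\noindent{\it 1. Jump kernel.}
The basic example is
$$ J(x)\asymp|x|^{-d-\al},\qquad x\ne0, \eqno(J(\al)) $$
where $\asymp$ indicates two-sided bounds up to positive constants. All we
need from this are the tail bound
$$ J(0,B(0,r)^c)\asymp r^{-\al},\qquad r\ge1, \eqno(T\!J(\al)) $$
and the smoothness condition of \cite{BBK},
$$ J(x)\le c\,r^{-d}\sum_{y\in B(x,r)}J(y),\qquad 1\le r\le\half|x|.
\eqno(U\!J\!S) $$

\noindent{\it 2. Heat kernel.}
We say UHD holds if
$$ p_{\phi(r)}(0,0)\le c\,r^{-d},\qquad r\ge1. \eqno(U\!H\!D) $$
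We say NDLB holds if there are $m\ge1$, $M\ge2$ and $c>0$ such that for all
$r\ge1$
$$ p_t^{B(0,Mr)}(x,y)\ge c\,r^{-d},\qquad x,y\in B(0,r),\quad
\phi(mr)\le t\le2\phi(mr). \eqno(N\!D\!L\!B) $$
We write H$(\al)$ for TJ$(\al)$ + UJS + UHD + NDLB. Proposition \ref{examples}
shows that {\it J$(\al)$ implies H$(\al)$}, and that for $\al<2$ so does
PHI$(\al)$.

\smallskip\noindent{\it 3. Capacity.}
Under UHD the walk is transient; see (\ref{gtail}). Let
$g(x,y)=\int_0^\infty p_t(x,y)\,dt$. For finite $A$ put
$$ u_A(x)=\bP^x(T_A<\infty),\qquad h_A=1-u_A, $$
$$ e_A(a)=1_A(a)\sum_xJ(x-a)h_A(x),\qquad \Cp(A)=\sum_ae_A(a). $$
Note that $h_A=0$ on $A$ and $e_A\le1$. We use the standard facts that
$\Cp(A)$ increases with $A$ and that
\begin{equation}\label{last}
u_A(x)=\sum_ag(x,a)e_A(a);
\end{equation}
see \cite[Section 25]{Sp}.

\smallskip\noindent{\it 4. The aggregate.}
Define a measure of total mass $\Cp(A)$ by
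\begin{equation}\label{nu}
\nu_A(x)=h_A(x)J(x,A).
\end{equation}
DLA is the Markov chain $(A_n)_{n\ge1}$ with $A_1=\{0\}$ in which $A_{n+1}$ is
obtained by adding to $A_n$ a site with law $\nu_{A_n}/\Cp(A_n)$. This is the
formula of \cite{AAK} for the last position before $T_A$ of a walk which
starts at infinity and is conditioned to hit $A$. We take it as the definition
in every dimension. Put $\rad(A)=\max_{x\in A}|x|$. The diameter of $A_n$ lies
between $\rad(A_n)$ and $2\rad(A_n)$.

We also use a continuous time version $(\sA_t)_{t\ge0}$. When $\sA_t=A$, each
$a\in A$ has a {\it child} at $x$ at rate $J(x-a)h_A(x)$; the site $x$ is then
added, and $a$ is called its {\it parent}. So $x$ is added at rate $\nu_A(x)$.
The total rate is $\Cp(A)\le|A|$, so there is no explosion. We write $\PP_A$
for the law of this process started at $A$, and $\PP=\PP_{\{0\}}$. Under $\PP$
its jump chain is $(A_n)$.

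\bigskip
We can now state our results.

\begin{theo}\label{Thm1}
Let $d\ge1$ and $0<\al<d$, and assume H$(\al)$. Then almost surely
\begin{align*}
\lim_{n\to\infty}\frac{\log\rad(A_n)}{\log n}
 &=\max\Big\{\frac1\al,\ \frac2{d+\al-\beta}\Big\},\\
\lim_{n\to\infty}\frac{\log\Cp(A_n)}{\log n}
 &=\min\Big\{1,\ \frac{2(d-\beta)}{d+\al-\beta}\Big\}.
\end{align*}
\end{theo}

So the lower bound in Theorem \ref{ThmA}(b) is the correct one, and on $\bZ$
the only change of exponent in the transient range is at $\al=\half$. When
$\theta>0$ we can remove the $o(1)$ from the exponent.

\begin{theo}\label{Thm2}
Assume H$(\al)$, with $\al<d<\al+\beta$, and define $r_n$ by $N(r_n)=n$. There
exist $c_1,c_2>0$ such that
$$ \PP\big(\lam^{-1}r_n\le\rad(A_n)\le\lam r_n\big)\ge1-c_1\lam^{-c_2},
\qquad n\ge2,\ \lam\ge1. $$
\end{theo}

\noindent{\bf Note.} If $\al\ne2$ then $r_n=n^{2/(d+\al-\beta)}$. The two
theorems give the following table. In its last two lines the walk has finite
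variance.
\begin{center}
\begin{tabular}{lll}
{\it Dimension}\qquad\qquad & {\it Range of $\al$}\qquad\qquad\qquad
 & {\it Order of the diameter}\\[3pt]
$d\le4$ & $0<\al\le d/2$ & $n^{1/\al+o(1)}$\\
$d\ge5$ & $0<\al\le d-2$ & $n^{1/\al+o(1)}$\\
$d=1$ & $1/2<\al<1$ & $n^2$\\
$d=2$ & $1<\al<2$ & $n$\\
$d=3$ & $3/2<\al<2$ & $n^{2/3}$\\
$d=3$ & $\al=2$ & $n^{2/3}(\log n)^{-1/3}$\\
$d=3$ & $2<\al<3$ & $n^{2/(1+\al)}$\\
$d\ge4$ & $d-2<\al<d$ & $n^{2/(d+\al-2)}$
\end{tabular}
\end{center}

\begin{rem}{\rm
1. Here is the heuristic meaning of (\ref{scales}). A cluster of radius $r$
which absorbs particles as well as a ball does gains $\kappa(r)$ particles per
unit time. Each of these has a child at distance $r$ at rate $r^{-\al}$. The
first such child appears at about time $\psi(r)$, when the cluster has about
$N(r)$ particles.

\noindent 2. Several ideas come from \cite{AABK,AAK}: bounding the diameter
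from above through a lower bound on capacity, running DLA in continuous time,
and regarding the end of a long jump as the seed of a new cluster. Lemma
\ref{radlow} is their lower bound argument, carried out in $\bZ^d$. The main
new step is Proposition \ref{recursion}. It controls the growth of a seed
uniformly over all possible surroundings, so that different seeds need not be
even approximately independent.
}\end{rem}

Section 2 contains the estimates on $h_A$ and $\nu_A$. In Section 3 we use
them to bound the capacity of $\sA_t$ from below, and in Section 4 we bound
its radius from above. Theorems \ref{Thm1} and \ref{Thm2} are proved in
Section 5. Section 6 gives examples of walks which satisfy H$(\al)$.

In Sections 2--5 we assume H$(\al)$. The letters $c,c'$ stand for positive
constants which may differ at each appearance, while $c_i$ keeps its value
within a statement and its proof. Unless we indicate otherwise, constants
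depend only on $d$, $\al$ and $J$.

\section{The escape probability near a ball}

We start with three estimates on capacity. All sets $A$, $F$, $U$ in this
section are finite.

\begin{lem}\label{caplem}
Let $z\in\bZ^d$ and $r\ge1$.

\noindent (a) $\sum_{x\in B(z,r)}u_A(x)\le c\,\phi(r)\Cp(A)$ for every $A$.

\noindent (b) If $F\subset B(z,r)$ and $x\in B(z,r)$ then
$$ \bP^x\big(T_F\le2\phi(mr),\ T_F<\tau_{B(z,Mr)}\big)
\ge c\,\Cp(F)/\kappa(r). $$
(c) $\Cp(B(z,r))\le c\,\kappa(r)$.
\end{lem}

\proof (a) By symmetry $p_t(x,y)\le p_t(0,0)$, and $p_t(0,0)$ decreases in
$t$. Since $\phi(2^kr)\le2^{k\beta}\phi(r)$ and $\beta<d$, UHD gives
\begin{equation}\label{gtail}
\int_{\phi(r)}^\infty p_t(x,y)\,dt
\le c\sum_{k\ge0}\phi(2^{k+1}r)(2^kr)^{-d}\le c'\phi(r)r^{-d}.
\end{equation}
The times $t\le\phi(r)$ contribute at most $\phi(r)$ to
$\sum_{x\in B(z,r)}g(x,a)$. So this sum is at most $c\phi(r)$ for every $a$,
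and (a) follows from (\ref{last}).

(b) Let $s=\phi(mr)$ and
$Z=\int_s^{2s}e_F(X_t)1_{(t<\tau_{B(z,Mr)})}\,dt$. By NDLB,
$$ \bE^xZ\ge c\,s\,r^{-d}\Cp(F)\ge c\,\Cp(F)/\kappa(r). $$
Now $Z$ vanishes off the event in (b). By the strong Markov property at $T_F$
and (\ref{last}), $\bE^xZ$ is at most the probability of that event times
$\sup u_F\le1$.

(c) Take $F=B(z,r)$ in (b). \qed

The next identity is the balayage formula that we need. It says that sweeping
the measure $h_A$ onto $A$ for a time $s$, and recording the site from which
each path enters $A$, produces $s\nu_A$.

\begin{lem}\label{balayage}
For all $A$, $U$ and $s>0$,
\begin{equation}\label{bal}
s\,\nu_A(U)=\sum_{x\notin A}h_A(x)\,\bP^x(T_A\le s,\ X_{T_A-}\in U).
\end{equation}
Moreover $\nu_A(U)\le\Cp(U)$.
\end{lem}

\proof For $x\notin A$ we have
\begin{equation}\label{levy}
\bP^x(T_A\le s,\ X_{T_A-}=y)=\int_0^sp_t^{A^c}(x,y)J(y,A)\,dt.
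\end{equation}
By symmetry and the Markov property, $\sum_xh_A(x)p^{A^c}_t(x,y)=h_A(y)$.
Multiplying (\ref{levy}) by $h_A(x)$ and summing over $x$ and over $y\in U$
gives (\ref{bal}).

The event in (\ref{bal}) implies that $T_U\le s$. So, using (\ref{levy}) with
$U$ in place of $A$, and symmetry again,
$$ s\,\nu_A(U)\le\sum_x\bP^x(T_U\le s)
=|U|+\int_0^s\sum_yJ(y,U)\,\bP^y(T_U>t)\,dt. $$
The integrand decreases to $\Cp(U)$ as $t\to\infty$. Divide by $s$ and let
$s\to\infty$. \qed

Part (a) of the following lemma takes the place of a Harnack inequality for
$h_A$.

\begin{lem}\label{harnack}
For each $\lam\ge1$ there is $b(\lam)\in(0,\half]$ with the following
property. Let $r\ge1$ and $\eta>0$, and suppose that $h_A\ge\eta$ on at least
half of $B(z,r)$. Let $U=B(z,M\lam r)$. Then

\noindent (a) $h_A(x)\ge\eta\big(2b(\lam)-u_{A\cap U}(x)\big)$ for
$x\in B(z,\lam r)$;

\noindent (b) $\nu_A(U)\ge b(\lam)\,\eta\,\Cp(A\cap B(z,\lam r))$.
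\end{lem}

\proof Let $\Gamma=\{x\in B(z,r):h_A(x)\ge\eta\}$. This set is disjoint from
$A$, and Lemma \ref{caplem}(a) applied to $u_\Gamma$ gives
$\Cp(\Gamma)\ge c\kappa(r)$.

(a) Lemma \ref{caplem}(b), with radius $\lam r$, gives
$\bP^x(T_\Gamma<\tau_U)\ge c(\lam)$. If $T_\Gamma<\tau_U$ and $X$ never hits
$A\cap U$, then $T_\Gamma<T_A$. So by the strong Markov property
$$ h_A(x)\ge\eta\,\bP^x(T_\Gamma<T_A)
\ge\eta\big(c(\lam)-u_{A\cap U}(x)\big). $$

(b) Let $F=A\cap B(z,\lam r)$ and $s=2\phi(m\lam r)$. If $X$ starts in
$\Gamma$, $T_F\le s$ and $T_F<\tau_U$, then $0<T_A\le s$ and $X_{T_A-}\in U$.
Keep only the terms $x\in\Gamma$ in (\ref{bal}) and use Lemma
\ref{caplem}(b). This gives
$$ \nu_A(U)\ge\frac{c\,\eta\,|\Gamma|\Cp(F)}{s\,\kappa(\lam r)}
\ge c(\lam)\,\eta\Cp(F). $$
\qed

Finally, UJS ensures that the long jumps from a site cannot all land in a
small set.

\begin{lem}\label{spread}
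There exist $L_0\ge2$ and $\gamma,c>0$ such that if $R\ge1$, $a\in\bZ^d$ and
$|E|\le2\gamma R^d$, then
$$ J(a,B(a,L_0R)-E)\ge cR^{-\al}. $$
\end{lem}

\proof By TJ$(\al)$ we can choose $L_0$ so that
$J(a,B(a,L_0R)-B(a,R))\ge c_1R^{-\al}$ for all $R\ge1$. UJS with $r=|x|/2$,
together with TJ$(\al)$, gives $J(x)\le c_2|x|^{-d-\al}$ for $|x|\ge4$, and
after increasing $c_2$ this holds for all $x\ne0$. So the sites of $E$
contribute at most $2\gamma c_2R^{-\al}$ to $J(a,B(a,L_0R)-B(a,R))$. Take
$\gamma=c_1/(4c_2)$. \qed

\section{Growth of the capacity}

Fix the constants
$$ L=2M^2+L_0,\qquad \Lambda=M(L+1),\qquad b=b(2)\wedge b(L+1). $$
By Lemma \ref{caplem}(a) and Markov's inequality we can choose
$0<\delta<\Cp(\{0\})$ so that, for all $z$, all $R\ge1$ and all finite $F$,
\begin{equation}\label{delta}
\Cp(F)\le\delta\kappa(R)\quad\hbox{implies}\quad
\big|\{x\in B(z,(L+1)R):u_F(x)>b\}\big|\le\tfrac14\gamma R^d.
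\end{equation}
For $\eta\in(0,1]$ we call a ball $B(z,r)$ {\it $\eta$-open} for $A$ if

\smallskip
(i) $h_A\ge\eta$ on at least half of $B(z,r)$, and

(ii) $\Cp(A\cap B(z,\Lambda r))\le\delta\kappa(r)$.

\smallskip\noindent
Otherwise we call it {\it $\eta$-closed}. So a ball is closed either because
it is screened or because it is close to a substantial part of $A$. A ball
which is $\eta$-closed for $A$ is $\eta$-closed for every larger set.

Let $r\ge1$ and $K\ge\Lambda$ be integers, and let $R=Kr$. The balls $B(y,r)$
with $y\in(2r+1)\bZ^d$ partition $\bZ^d$, and we call them {\it cells}. Given
$z$, let $\sQ$ be the set of cells which meet $B(z,LR)$. These cells lie in
$B(z,(L+1)R)$, and $|\sQ|\le cK^d$.

\begin{lem}\label{geom}
There exist $K_0\ge\Lambda$ and $c_1>0$ such that the following hold whenever
$K\ge K_0$ and $B(z,R)$ is $\eta$-open for $A$.

\noindent (a) If $a\in B(z,R)$ and $B(a,r)$ is $b\eta$-closed, then
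$\nu_A(B(z,2M^2R))\ge c_1\eta\,\kappa(r)$.

\noindent (b) $h_A\ge b\eta$ at all but at most $\frac14\gamma R^d$ sites of
$B(z,(L+1)R)$.

\noindent (c) The $b\eta$-closed cells in $\sQ$ cover at most $\gamma R^d$
sites.
\end{lem}

\proof (a) Let $F'=A\cap B(z,2MR)$. We claim that $\Cp(F')\ge c\kappa(r)$. If
(ii) fails for $B(a,r)$ this is clear, since $B(a,\Lambda r)\subset B(z,2R)$.
If (i) fails, then $h_A<b\eta$ on more than half of $B(a,r)$. At these sites
$u_{F'}>b$, by Lemma \ref{harnack}(a) applied to $B(z,R)$ with $\lam=2$. The
claim then follows from Lemma \ref{caplem}(a). Now apply Lemma
\ref{harnack}(b) to $B(z,R)$ with $\lam=2M$.

(b) Let $F=A\cap B(z,\Lambda R)$ and $W=\{x\in B(z,(L+1)R):u_F(x)>b\}$. By
(ii) and (\ref{delta}), $|W|\le\frac14\gamma R^d$. By Lemma \ref{harnack}(a)
with $\lam=L+1$, we have $h_A\ge b\eta$ on $B(z,(L+1)R)-W$.

(c) The cells which have more than half of their sites in $W$ cover at most
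$2|W|\le\half\gamma R^d$ sites. Let $B(y,r)\in\sQ$ be any other $b\eta$-closed
cell. On at least half of it we have both $h_A\ge b\eta$ and
$h_F\ge1-b\ge\half$. So it is (ii) that fails for this cell. Since
$B(y,\Lambda r)\subset B(z,\Lambda R)$, this means that
$\Cp(F\cap B(y,\Lambda r))>\delta\kappa(r)$. We apply Lemma \ref{harnack}(b)
to the set $F$ and the ball $B(y,r)$, with $\lam=\Lambda$, and obtain
$$ \nu_F(B(y,M\Lambda r))\ge\half b(\Lambda)\,\delta\,\kappa(r). $$
No site lies in more than $(M\Lambda+1)^d$ of the balls $B(y,M\Lambda r)$, and
the total mass of $\nu_F$ is $\Cp(F)\le\delta\kappa(R)$. Hence there are at
most $c\kappa(R)/\kappa(r)$ such cells. They cover at most
$c'R^d\phi(r)/\phi(Kr)$ sites, and for large $K$ this is less than
$\half\gamma R^d$, uniformly in $r$. \qed

Let $\zeta(z,r,\eta)$ be the first time at which $B(z,r)$ is $\eta$-closed for
$\sA_t$, and define
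$$ \Theta(r)=\sup\ \eta\,\EE_A\,\zeta(z,r,\eta). $$
The supremum is over all $z$, all $\eta\in(0,1]$, and {\it all} finite $A$
which meet $B(z,r)$. Since $\delta\kappa(1)<\Cp(\{0\})$, we have
$\Theta(1)=0$. If $A$ meets $B(z,r)$ then so does $\sA_t$ for every $t$. So
Markov's inequality and the Markov property give, for such $A$,
\begin{equation}\label{geomtail}
\PP_A\big(\zeta(z,r,\eta)>2j\,\Theta(r)/\eta\big)\le2^{-j},\qquad
j=1,2,\dots.
\end{equation}

\begin{pro}\label{recursion}
There is a constant $c_1$, not depending on $K$, such that for all integers
$K\ge K_0$ and $r\ge1$,
$$ \Theta(Kr)\le c_1(\log K)\,\Theta(r)+c_1K^{d+\al}\psi(r). $$
\end{pro}

\proof We may assume that $\Theta(r)<\infty$. Let $R=Kr$, let $\sA_0=A$
contain a site $a_0\in B(z,R)$, and write $\zeta=\zeta(z,R,\eta)$. We define
stopping times $\sigma_1\le\sigma_2\le\sigma_3\le\sigma_4$ with
$\zeta\le\sigma_4$. We use the following consequence of optional stopping. If,
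between two stopping times, a counting process has rate at least $\rho$ and
makes at most $k$ jumps, then the mean length of the interval is at most
$k/\rho$.

\smallskip\noindent{\it Step 1: the first seed grows.}
Let $\sigma_1=\zeta(a_0,r,b\eta)$. Then $\EE_A\sigma_1\le\Theta(r)/(b\eta)$.

\smallskip\noindent{\it Step 2: particles accumulate.}
Let $B^*=B(z,2M^2R)$. Let $\sigma_2$ be the first time $t\ge\sigma_1$ at which
either $|\sA_t\cap B^*|\ge N(r)$ or $t\ge\zeta$. For $\sigma_1\le t<\sigma_2$,
Lemma \ref{geom}(a) shows that sites of $B^*$ are added at rate at least
$c\eta\kappa(r)$. As $N(r)\ge1$,
$$ \EE_A(\sigma_2-\sigma_1)\le\frac{\lceil N(r)\rceil}{c\,\eta\,\kappa(r)}
\le\frac{c'\psi(r)}\eta. $$

\noindent{\it Step 3: many cells are seeded.}
Let $V_t$ be the union of the cells in $\sQ$ which meet $\sA_t$. Let
$\sigma_3$ be the first time $t\ge\sigma_2$ at which either
$|V_t|>\gamma R^d$ or $t\ge\zeta$. Suppose that $\sigma_2\le t<\sigma_3$, and
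let
$$ E=V_t\cup\{x\in B(z,LR):h_{\sA_t}(x)<b\eta\}. $$
By Lemma \ref{geom}(b), $|E|\le2\gamma R^d$. If $a\in\sA_t\cap B^*$ then
$B(a,L_0R)\subset B(z,LR)$. So by Lemma \ref{spread}, $a$ has children in
$B(z,LR)-E$ at rate at least $c\,b\,\eta R^{-\al}$. There are at least $N(r)$
such $a$, and each such child adds a cell to $V_t$. Therefore, by
(\ref{scales}),
$$ \EE_A(\sigma_3-\sigma_2)\le\frac{c\,|\sQ|R^\al}{\eta N(r)}
\le\frac{c'K^{d+\al}\psi(r)}\eta. $$

\noindent{\it Step 4: all the seeds grow.}
Let $\sigma_4$ be the first time $t\ge\sigma_3$ at which every cell in
$V_{\sigma_3}$ is $b\eta$-closed. By the strong Markov property at $\sigma_3$,
(\ref{geomtail}) and a union bound,
$$ \EE_A(\sigma_4-\sigma_3)\le\frac{2\Theta(r)}{b\eta}
\sum_{j\ge0}\big(1\wedge|\sQ|2^{-j}\big)
\le\frac{c\,(\log K)\,\Theta(r)}\eta. $$

Suppose that $\zeta>\sigma_4$. Then $|V_{\sigma_3}|>\gamma R^d$. So at time
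$\sigma_4$ the $b\eta$-closed cells in $\sQ$ cover more than $\gamma R^d$
sites, while $B(z,R)$ is still $\eta$-open. This contradicts Lemma
\ref{geom}(c). Hence $\zeta\le\sigma_4$, and we add the four estimates. \qed

Let $S(v)=\inf\{t:\Cp(\sA_t)\ge v\}$.

\begin{cor}\label{captime}
(a) If $\theta>0$ then $\EE\,S(\kappa(r))\le c\,\psi(r)$ for all $r\ge1$.

\noindent (b) If $\theta\le0$ then $\EE\,S(v)\le c(\eps)v^\eps$ for all
$\eps>0$ and $v\ge1$.
\end{cor}

\proof Let $c_1$ be as in Proposition \ref{recursion}. Since $\Theta(1)=0$,
\begin{equation}\label{iter}
\Theta(K^k)\le c_1K^{d+\al}\sum_{j=0}^{k-1}(c_1\log K)^{k-1-j}\psi(K^j).
\end{equation}
If $\theta>0$ then $\psi(K^j)\le cK^{-(k-j)\theta/2}\psi(K^k)$. We fix
$K\ge K_0$ with $c_1\log K\le\half K^{\theta/2}$, and (\ref{iter}) gives
$\Theta(K^k)\le c\psi(K^k)$. If $\theta\le0$ then $\psi\le1$. We fix
$K\ge K_0$ with $2\le c_1\log K\le K^{\eps(d-\beta)}$, and (\ref{iter}) gives
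$\Theta(K^k)\le c(\eps)\kappa(K^k)^\eps$.

There is $c_2\in(0,1]$ such that $\Cp(A)\ge c_2\kappa(\rho)$ whenever
$B(0,\rho)$ is $\half$-closed for $A$. This is clear if (ii) fails, and
follows from Lemma \ref{caplem}(a) if (i) fails. So
$\EE\,S(c_2\kappa(\rho))\le2\Theta(\rho)$. Given $r\ge1$, take for $\rho$ the
least power of $K$ with $c_2\kappa(\rho)\ge\kappa(r)$. Then
$r\le\rho\le c(K)r$. This proves (a), and (b) follows on writing
$v=\kappa(r)$. \qed

\section{The speed of the aggregate}

In this section we assume that $\theta>0$, and prove that the aggregate needs
a time of order $\psi(R)$ to travel a distance $R$. We first show that a
recently invaded ball is unlikely to be the source of a long jump.

\begin{lem}\label{early}
Let $1\le r\le R$ and $0<\eps\le1$. Let $B$ be a ball of radius at most $5R$
with $|A\cap B|\le1$. The $\PP_A$-probability that by time $\eps\psi(R)$ some
particle in $B$ has a child at distance more than $r$ is at most
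$c\,\eps(R/r)^\al$.
\end{lem}

\proof By Lemmas \ref{balayage} and \ref{caplem}(c),
$\EE_A|\sA_t\cap B|\le1+c\,t\,\kappa(R)$. By TJ$(\al)$ each particle has
children at distance more than $r$ at rate at most $cr^{-\al}$. So the mean
number of the births in question is at most
$$ c\,r^{-\al}\big(\eps\psi(R)+\eps^2\psi(R)^2\kappa(R)\big). $$
By (\ref{scales}), $\psi(R)^2\kappa(R)=R^\al$ and $\psi(R)\le R^\al$. \qed

We now use a quadratic recursion between scales, of a kind familiar in
percolation; see for example \cite{Go}.

\begin{pro}\label{speed}
For all $R\ge1$ and $t>0$,
$$ \PP(\rad(\sA_t)>R)\le c\,t/\psi(R). $$
\end{pro}

\proof Fix $\eps\in(0,1]$. Let $\sigma(y,\rho)$ be the first time at which
$\sA_t$ meets $B(y,\rho)$. We call the pair $(y,r)$ {\it fast} if
$$ \sigma(y,3r)<\infty,\qquad \sigma(y,r)\le\sigma(y,3r)+\eps\psi(r), $$
and every particle born in $B(y,2r)$ up to and including time $\sigma(y,r)$
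has its parent in $B(y,3r)$. This event is determined at time $\sigma(y,r)$.
Let $f(r)$ be the supremum of $\PP_A((y,r)\hbox{ is fast})$ over all $y$ and
all finite non-empty $A$ disjoint from $B(y,3r)$.

For such $A$, the first particle in $B(y,3r)$ has its parent outside that
ball. If $(y,r)$ is fast, this particle is therefore not in $B(y,2r)$, and a
second one must be born in $B(y,3r)$ within time $\eps\psi(r)$. By Lemma
\ref{balayage} it follows that $f(1)\le c\eps$.

As $\theta<1$, we can fix an integer $K$ with
$q=\lfloor K/6\rfloor\ge K^\theta+2$. We claim that for integers $r\ge1$
\begin{equation}\label{quad}
f(Kr)\le c_1\big(f(r)^2+\eps\big),
\end{equation}
with $c_1$ independent of $r$ and $\eps$. Let $R=Kr$, and let $A$ be disjoint
from $B(z,3R)$. Let $H$ be the event that, within time $\eps\psi(R)$ after
$\sigma(z,3R)$, a particle in $B(z,3R)$ has a child at distance more than $r$.
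By the strong Markov property and Lemma \ref{early},
$\PP_A(H)\le cK^\al\eps$.

Suppose that $(z,R)$ is fast and that $H$ does not occur. Then
\begin{equation}\label{short}
\begin{array}{c}
\hbox{every particle born in $B(z,2R)$ by time $\sigma(z,R)$}\\
\hbox{is within distance $r$ of its parent.}
\end{array}
\end{equation}
For $0\le j\le q$ let $\rho_j=2R-6jr\ge R$ and $s_j=\sigma(z,\rho_j)$, and let
$x_j$ be the particle born at time $s_j$. It is then the only particle in
$B(z,\rho_j)$, and by (\ref{short}) we have $|x_j-z|>\rho_j-r$. For $j\ge1$
choose $y_j\in r\bZ^d$ with $|y_j-x_j|\le r$. Then
$B(y_j,3r)\subset B(z,\rho_{j-1}-2r)$, and so
$$ s_{j-1}<\sigma(y_j,3r)\le\sigma(y_j,r)\le s_j. $$
By (\ref{short}) again, $(y_j,r)$ is fast whenever
$s_j-s_{j-1}\le\eps\psi(r)$. Since
$s_q-s_0\le\eps\psi(R)\le K^\theta\eps\psi(r)$, this holds for at least two
values of $j$. Thus there are $y,y'\in r\bZ^d\cap B(z,2R)$ such that
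$$ (y,r)\hbox{ is fast},\qquad\sigma(y,r)<\sigma(y',3r),\qquad
(y',r)\hbox{ is fast}. $$
For given $y$ and $y'$ this has probability at most $f(r)^2$, by the strong
Markov property at $\sigma(y,r)$. There are at most $(4K+1)^{2d}$ pairs, and
(\ref{quad}) follows.

Increase $c_1$ so that $c_1\ge1$ and $f(1)\le c_1\eps$, and suppose that
$4c_1^2\eps\le1$. Induction using (\ref{quad}) gives $f(K^k)\le2c_1\eps$ for
all $k\ge0$.

Now let $\sA_0=\{0\}$, $r=K^k$ and $t=\eps\psi(r)$. Suppose that
$\rad(\sA_t)>5r$, and that by time $t$ no particle in $B(0,5r)$ has had a
child at distance more than $r$. The first particle $x$ outside $B(0,5r)$ then
has $|x|\le6r$, and all births up to that of $x$ are within distance $r$ of
the parent. Choose $y\in r\bZ^d$ with $|y-x|\le r$. Then $4r<|y|\le7r$, so
$0\notin B(y,3r)$, and $(y,r)$ is fast. There are at most $15^d$ choices of
$y$. With Lemma \ref{early} this gives
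$$ \PP(\rad(\sA_t)>5r)\le c\,\eps=c\,t/\psi(r). $$
After increasing $c$ this also holds when $t/\psi(r)>1/(4c_1^2)$. For $R\ge5$
we take the largest $r=K^k$ with $5r\le R$, and use $\psi(R)\le c\psi(r)$. For
$R<5$ we use $\PP(\sA_t\ne\{0\})\le t$. \qed

\section{Consequences for the discrete aggregate}

\begin{lem}\label{radlow}
For $n\ge2$ and $R\ge1$,
$$ \PP(\rad(A_n)\le R)\le
\exp\Big(-c\max\Big\{\frac n{R^\al},\ \frac{n^2}{N(R)^2}\Big\}\Big). $$
\end{lem}

\proof Let $A\subset B(0,R)$ and $\rho=\lam R$ with $\lam\ge1$, and put
$$ E=B(0,R)\cup\{x\in B(0,(L_0+1)\rho):u_A(x)>\half\}. $$
By Lemma \ref{caplem}(a) and (c),
$|E|\le c\rho^d\big(\lam^{-d}+\kappa(R)/\kappa(\rho)\big)$. We fix $\lam$,
independent of $R$, so large that $|E|\le2\gamma\rho^d$. Applying Lemma
\ref{spread} with radius $\rho$ to each $a\in A$ gives
$\nu_A(B(0,R)^c)\ge c|A|R^{-\al}$. Also $\Cp(A)\le|A|\wedge c\kappa(R)$. So if
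$A_k\subset B(0,R)$, the next site lies outside $B(0,R)$ with conditional
probability at least $cR^{-\al}\max\{1,k/\kappa(R)\}$. Use this for
$k=1,\dots,n-1$. \qed

Let $t_n$ be the time at which $\sA_t$ first has $n$ particles. Then
$t_n=\sum_{k<n}\xi_k/\Cp(A_k)$, where the $\xi_k$ are exponential with mean
one and independent of $(A_k)$.

\begin{lem}\label{clock}
For all $n\ge1$ and $v>0$,
$$ \PP(\Cp(A_n)<v)\le\frac vn\,\EE\,S(v),\qquad
\EE\,t_n\le\EE\,S(v)+\frac nv. $$
\end{lem}

\proof Since $\Cp(A_k)$ increases with $k$, we have
$$ S(v)=\sum_{k\ge1}1_{(\Cp(A_k)<v)}\,\frac{\xi_k}{\Cp(A_k)}. $$
So $S(v)\ge v^{-1}1_{(\Cp(A_n)<v)}\sum_{k\le n}\xi_k$, and
$t_n\le S(v)+v^{-1}\sum_{k<n}\xi_k$. Take expectations. \qed

\noindent{\it Proof of Theorem \ref{Thm2}.}
Here $\theta>0$. Since $n/\kappa(r_n)=\psi(r_n)$, Lemma \ref{clock} with
$v=\kappa(r_n)$ and Corollary \ref{captime}(a) give $\EE\,t_n\le c\psi(r_n)$.
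By Proposition \ref{speed}, for every $t>0$,
$$ \PP(\rad(A_n)>\lam r_n)\le\PP(t_n>t)+\PP(\rad(\sA_t)>\lam r_n)
\le\frac{c\,\psi(r_n)}t+\frac{c\,t}{\psi(\lam r_n)}. $$
We have $\psi(\lam r_n)\ge c\lam^{\theta/2}\psi(r_n)$. So the choice
$t=\lam^{\theta/4}\psi(r_n)$ bounds the right side by $c\lam^{-\theta/4}$.

For the lower bound we may assume that $r_n/\lam\ge1$, because
$\rad(A_n)\ge1$. Then $N(r_n/\lam)^2\le\lam^{-\al}n^2$, and Lemma \ref{radlow}
gives $\PP(\rad(A_n)\le r_n/\lam)\le\exp(-c\lam^\al)$. \qed

\noindent{\it Proof of Theorem \ref{Thm1}.}
Call a sequence of events {\it likely} if the $n$th one fails with probability
$O(n^{-a})$ for some $a>0$. Both $\rad(A_n)$ and $\Cp(A_n)$ increase with $n$.
So, by the Borel--Cantelli lemma along the powers of $2$, it is enough to show
that the upper and lower bounds are likely when an arbitrarily small error is
allowed in the exponent. Let $\eps>0$ be small.

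Suppose first that $\theta>0$. The two limits in the theorem are then
$2/(d+\al-\beta)$ and $2(d-\beta)/(d+\al-\beta)$, which are the exponents of
$r_n$ and $\kappa(r_n)$. By Theorem \ref{Thm2} it is likely that
$n^{-\eps}r_n\le\rad(A_n)\le n^\eps r_n$. On this event
$\Cp(A_n)\le c\kappa(n^\eps r_n)$, by Lemma \ref{caplem}(c). Lemma \ref{clock}
and Corollary \ref{captime}(a) give
$$ \PP(\Cp(A_n)<\kappa(r))\le cN(r)/n,\qquad r\ge1. $$
So it is likely that $\Cp(A_n)\ge\kappa(r_n^{1-\eps})$.

Now suppose that $\theta\le0$, so that the two limits are $1/\al$ and $1$. We
always have $\Cp(A_n)\le n$. Lemma \ref{clock} and Corollary \ref{captime}(b)
give
$$ \PP(\Cp(A_n)<n^{1-\eps})\le c(\eps)n^{-\eps^2},\qquad
\EE\,t_n\le c(\eps)n^\eps. $$
The first inequality settles the capacity. By Lemma \ref{radlow} it is likely
that $\rad(A_n)\ge n^{(1-\eps)/\al}$.

It remains to bound the radius from above. Let $\ell=n^{(1+2\eps)/\al}$.
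Before time $t_n$, children at distance more than $\ell$ from their parents
are born at total rate at most $cn\ell^{-\al}$. The mean number of them in
$A_n$ is thus at most $cn\ell^{-\al}\EE\,t_n\le c(\eps)n^{-\eps}$, and it is
likely that there are none. Next, let $Z_k(t)$ be the number of descendants of
$0$ of generation $k$ at time $t$. Each particle has children at rate at most
$1$, so $\EE Z_k(t)\le\int_0^t\EE Z_{k-1}(s)\,ds$, and hence
$\EE Z_k(t)\le t^k/k!$. Take $t=n^{2\eps}$ and $k=\lceil n^{3\eps}\rceil$. It
is likely that $t_n\le t$ and $Z_k(t)=0$. When all these events occur,
$\rad(A_n)\le k\ell\le2n^{3\eps+(1+2\eps)/\al}$. \qed

\section{Examples}

We finish by checking H$(\al)$ for the walks mentioned in the introduction.
Cases (b) and (c) below assume no pointwise lower bound on the long jumps.

\begin{pro}\label{examples}
Let $0<\al<d$. Then H$(\al)$ holds in each of the following cases:

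\noindent (a) J$(\al)$ holds;

\noindent (b) $\al>2$, TJ$(\al)$ and UJS hold, and $J$ is positive at the unit
coordinate vectors;

\noindent (c) $\al<2$ and $X$ satisfies the inequality PHI$(\al)$ of
\cite{BBK}.
\end{pro}

\proof (a) and (b). Clearly J$(\al)$ implies TJ$(\al)$ and UJS. Summing
TJ$(\al)$ over dyadic shells gives
\begin{equation}\label{pruitt}
\sum_xJ(x)\big(1\wedge|x|^2/r^2\big)\le c/\phi(r),\qquad r\ge1.
\end{equation}
Let $\Psi(k)=\sum_xJ(x)(1-\cos k\cdot x)$. Then
\begin{equation}\label{symbol}
\Psi(k)\asymp1/\phi(\pi/|k|),\qquad k\in[-\pi,\pi]^d-\{0\}.
\end{equation}
The upper bound follows from (\ref{pruitt}). The unit coordinate vectors give
$\Psi(k)\ge c|k|^2$, which is the lower bound if $\al>2$ or if $|k|\ge1/d$. In
the remaining case J$(\al)$ holds. We then keep the terms with
$|x|\le1/(d|k|)$, for which $1-\cos k\cdot x\ge(k\cdot x)^2/3$, and obtain
$$ \Psi(k)\ge c|k|^2\sum_{0<|x|\le1/(d|k|)}|x|^{2-d-\al}
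\ge c'/\phi(\pi/|k|). $$

Let $\rho\ge1$ and $\half\phi(\rho)\le t\le2\phi(\rho)$. By (\ref{symbol}),
$t\Psi(k)\le c$ for $|k|\le\pi/\rho$, and $t\Psi(k)\ge c(\rho|k|)^{\beta/2}$
for $|k|\ge\pi/\rho$. Since
$p_t(0,x)=(2\pi)^{-d}\int_{[-\pi,\pi]^d}e^{-t\Psi(k)}\cos(k\cdot x)\,dk$, we
get
\begin{equation}\label{free}
c_1\rho^{-d}\le p_t(0,0)\le c_2\rho^{-d},\qquad
0\le p_t(0,0)-p_t(0,x)\le c_2|x|^2\rho^{-d-2}.
\end{equation}
This proves UHD. Now let $\rho=mr$, $\phi(\rho)\le t\le2\phi(\rho)$ and
$x,y\in B(0,r)$. If $m$ is large, (\ref{free}) gives
$p_t(x,y)\ge\half c_1\rho^{-d}$. Let $B=B(0,Mr)$. A path from $x$ to $y$ which
leaves $B$ is outside $B$ at some time in the first or the second half of
$[0,t]$. Reversing time in the second case gives
$$ p_t(x,y)-p_t^B(x,y)\le
\big(\bP^x(\tau_B\le t)+\bP^y(\tau_B\le t)\big)\,p_{t/2}(0,0). $$
Separate the jumps longer than $R$, and apply Doob's inequality to the sum of
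the others. By (\ref{pruitt}) this gives
$\bP^x(\tau_{B(x,R)}\le t)\le ct/\phi(R)$. So if $M$ is large, the right side
of the last display is at most $\frac14c_1\rho^{-d}$. This proves NDLB.

(c) The balls in \cite{BBK} are those of the graph metric, which we denote by
$\widetilde B(x,R)$. By \cite[Proposition 4.11]{BBK}, PHI$(\al)$ implies UHD,
UJS and $J(x)\le c|x|^{-d-\al}$, and the last of these gives the upper bound
in TJ$(\al)$. By \cite[Proposition 5.8(a)]{BBK} and translation invariance,
there is $c_3>0$ with $J(0,\widetilde B(0,c_3r)^c)\ge cr^{-\al}$ for $r\ge1$.
This gives the lower bound in TJ$(\al)$. Finally, \cite[Theorem 4.2]{BBK}
gives $p_{R^\al}^{\widetilde B(0,R)}(x,y)\ge cR^{-d}$ for $R\ge1$ and
$x,y\in\widetilde B(0,R/2)$. Using this for $2dr\le R\le2^{1/\al}\cdot2dr$
yields NDLB with $m=2d$. \qed

\begin{rem}{\rm
We do not determine the exponent when $\al\ge d$. In dimensions $1$ and $2$
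the walk is then recurrent. For $d\ge3$ one has $\theta\ge1$, and the proof of
Proposition \ref{speed} breaks down, because chains of short jumps can keep up
with the long ones. In particular our results say nothing about nearest
neighbor DLA. We note, however, that for $d=1$ the formula $2/(d+\al-\beta)$
also gives both of the exponents for recurrent walks in Theorem \ref{ThmA}(a).
}\end{rem}

\begin{thebibliography}{AABK}

\bibitem[Am]{Am} G. Amir. One-dimensional long-range diffusion-limited
aggregation III: the limit aggregate. {\it Ann. Inst. Henri Poincar\'e Probab.
Stat.} {\bf 53} (2017).

\bibitem[AABK]{AABK} G. Amir, O. Angel, I. Benjamini and G. Kozma.
One-dimensional long-range diffusion-limited aggregation I. {\it Ann. Probab.}
{\bf 44} (2016), 3546--3579.

\bibitem[AAK]{AAK} G. Amir, O. Angel and G. Kozma. One-dimensional long-range
diffusion limited aggregation II: the transient case. {\it Ann. Appl. Probab.}
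{\bf 27} (2017), 1886--1922.

\bibitem[BBK]{BBK} M.T. Barlow, R.F. Bass and T. Kumagai. Parabolic Harnack
inequality and heat kernel estimates for random walks with long range jumps.
{\it Math. Z.} {\bf 261} (2009), 297--320. Statement numbers refer to the
arXiv version of February 2007.

\bibitem[BL]{BL} R.F. Bass and D.A. Levin. Transition probabilities for
symmetric jump processes. {\it Trans. Amer. Math. Soc.} {\bf 354} (2002),
2933--2953.

\bibitem[BY]{BY} I. Benjamini and A. Yadin. Upper bounds on the growth rate of
diffusion limited aggregation. Preprint, 2017.

\bibitem[CKW]{CKW} Z.-Q. Chen, T. Kumagai and J. Wang. Stability of parabolic
Harnack inequalities for symmetric non-local Dirichlet forms. {\it J. Eur.
Math. Soc.} {\bf 22} (2020), 3747--3803.

\bibitem[Go]{Go} J.-B. Gou\'er\'e. Subcritical regimes in the Poisson Boolean
model of continuum percolation. {\it Ann. Probab.} {\bf 36} (2008),
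1209--1220.

\bibitem[K1]{K1} H. Kesten. How long are the arms in DLA? {\it J. Phys. A}
{\bf 20} (1987), L29--L33.

\bibitem[K2]{K2} H. Kesten. Upper bounds for the growth rate of DLA.
{\it Physica A} {\bf 168} (1990), 529--535.

\bibitem[Sp]{Sp} F. Spitzer. {\it Principles of Random Walk}, 2nd ed.
Springer, New York, 1976.

\bibitem[WS]{WS} T.A. Witten and L.M. Sander. Diffusion-limited aggregation, a
kinetic critical phenomenon. {\it Phys. Rev. Lett.} {\bf 47} (1981),
1400--1403.

\end{thebibliography}

\end{document}
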